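\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Car}{\mathbf C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\sC}{\mathscr C}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\gr}{gr}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}

\title[Frobenius splittings and log canonical centers]{Log canonical centers and the number of Frobenius splittings in large characteristic}
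\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13A35, 14B05, 14F40, 14G17}
\keywords{Splitting prime, $F$-splitting ratio, log canonical center, Cartier operator}

\begin{abstract}
Let $(X,\Delta)$ be a complex log canonical pair. We show that its reduction modulo any large prime is $F$-pure at a point if and only if it is $F$-pure at the generic point of the minimal log canonical center through that point. When this holds, the splitting prime is the ideal of that center, and the $F$-splitting ratio has a positive lower bound independent of the prime. No ordinarity conjecture is assumed. As a consequence, the conjecture that $\Q$-Gorenstein log canonical singularities have dense $F$-pure type is equivalent to the ordinarity conjecture for Calabi--Yau varieties, and it holds whenever the minimal center has codimension at most three.
\end{abstract}

\maketitle

\section{Introduction}

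Let $R$ be the local ring at a closed point of a variety over a perfect field of characteristic $p>0$, and let $a_e$ be the largest rank of a free summand of $R^{1/p^e}$. Suppose that $R$ is \emph{$F$-pure}, which means that the $a_e$ are non-zero. M.~Blickle, K.~Schwede and K.~Tucker \cite{BST} determined the growth of these numbers:
\[
a_e\sim r_F(R)\,p^{e\dim(R/P)}\qquad\text{with}\qquad r_F(R)>0 .
\]
Here $P$ is the \emph{splitting prime} of I.~Aberbach and F.~Enescu \cite{AE}, and $r_F(R)$ is the \emph{$F$-splitting ratio}. If $P=0$, the ratio is the $F$-signature. The same formula holds for pairs.

In the dictionary between Frobenius and birational geometry, $F$-purity stands for log canonicity and $V(P)$ stands for the minimal log canonical (lc) center; see \cite[Remark 2.14]{BST}. In a fixed characteristic this is only an analogy, since $V(P)$ can be smaller than the minimal center (Example~\ref{ex:legendre}). We study what happens as $p$ grows.

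\begin{question}\label{ques}
Suppose $R$ is the reduction modulo $p\gg0$ of a complex log canonical singularity. When is $R$ $F$-pure, what is its splitting prime, and does $r_F(R)$ stay away from zero?
\end{question}

For Kawamata log terminal (klt) singularities, work of N.~Hara \cite{Hara} and of V.~Mehta and V.~Srinivas \cite{MS} shows that $R$ is $F$-pure with $P=0$. The last part of the question was raised in this case in \cite[Question 5.9]{CRST}. It was recently settled by R.~Ajit and D.~Apsley \cite{AA} and by H.~Luo and T.~Polstra \cite{LP}.

Beyond the klt case the problem becomes arithmetic: the cone over an elliptic curve is $F$-pure only at ordinary primes. Schwede showed that lc centers reduce to subvarieties compatible with Frobenius splittings \cite{SchCenters}, which gives one inclusion for $P$. S.~Takagi \cite{Tak} deduced $F$-purity for a dense set of primes from the weak ordinarity conjecture of \cite{MuS}, which concerns all smooth projective varieties. O.~Fujino and Takagi \cite{FT} showed that, when the non-klt locus is an isolated point, only Calabi--Yau varieties are needed.

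Our main result answers Question~\ref{ques} at every large prime. We count $X$ itself as an lc center, and refer to Section~\ref{sec:reduction} for the term \emph{general reduction}. Over a number field it means reduction at any prime outside a finite set.

\begin{theorem*}[Theorem~\ref{thm:main}]
Let $(X,\Delta)$ be a complex log canonical pair. There is a constant $\gamma>0$ with the following property. Let $x$ be a closed point of a general reduction $(X_k,\Delta_k)$, and let $Z$ be the smallest lc center with $x\in Z_k$.
\begin{enumerate}
\item The pair $(X_k,\Delta_k)$ is $F$-pure at $x$ if and only if it is $F$-pure at the generic point of $Z_k$.
\item In that case, the splitting prime at $x$ is the ideal of $Z_k$, and the $F$-splitting ratio at $x$ is at least $\gamma$.
\end{enumerate}
\end{theorem*}

The condition in (a) says that one Hasse invariant attached to $Z$ is not identically zero. So the arithmetic of $p$ decides only whether splittings exist along $Z$. If they do, their number is determined in characteristic zero up to a bounded factor. Taking $Z=X$ recovers the uniform positivity theorem of \cite{AA,LP}.

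Part (a) also bears on the conjecture that log canonical singularities have \emph{dense $F$-pure type}, that is, have $F$-pure reductions at a dense set of primes (see \cite{HW,FT,Tak}).

\begin{theorem*}
\leavevmode
\begin{itemize}
\item[(i)] \textup{(Corollary~\ref{cor:dense})} The conjecture for $\Q$-Gorenstein singularities of dimension at most $m+1$ is equivalent to the ordinarity conjecture for Calabi--Yau varieties of dimension at most $m$. It holds, in any dimension, at every point whose minimal lc center has codimension at most three.
\item[(ii)] \textup{(Corollary~\ref{cor:global})} Let $X$ be a smooth complex projective variety such that $-K_X$ is semiample of Iitaka dimension at least $\dim X-2$. Then a dense set of reductions of $X$ are globally $F$-split.
\end{itemize}
\end{theorem*}

A condition on monodromy gives $F$-purity at all large primes in any codimension (Corollary~\ref{cor:monodromy}). We do not prove the ordinarity conjecture, so the general conjecture on dense $F$-pure type remains open. Nor do we show that the splitting ratios converge as $p\to\infty$.

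Here is an outline of the proof. Adjunction produces a smooth variety $W$, projective over $Z$, with a top-degree form $\omega$. Splittings on $X$ are then governed by the Cartier operator on $\cO_Z\,\omega$; compare \cite{SchAdj,DS}. This operator involves a Hasse invariant whose degree grows with $p$. Results on reductions of a fixed klt pair therefore do not apply.

To get around this, we extend the Cartier operator to the middle de Rham cohomology $H$ of the fibers of $W\to Z$. There, the theorem of P.~Deligne and L.~Illusie \cite{DI} and the hard Lefschetz theorem give a strong form of surjectivity. To return from $H$ to $\cO_Z\,\omega$, we show that each component of the Cartier operator factors through a single irreducible summand of the Gauss--Manin connection. Within that summand, any non-zero class of bounded degree generates the others under differential operators that do not depend on $p$. Integration by parts completes the argument.

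Several ideas here have antecedents. The use of \cite{DI} to prove surjectivity comes from \cite{Hara,MS}. Differentiating a polynomial down to a constant is the mechanism of \cite{AA,LP}. Differential equations have been used to control Hasse invariants since J.~Igusa \cite{Igusa}; see also \cite{OgusHasse}. The factorization through one irreducible summand (Lemma~\ref{lem:projectors}) resembles the minimal slope theorem for $F$-isocrystals \cite{Tsuzuki}, which we do not use.

\section{Preliminaries}

Varieties are integral, and $k$ denotes an algebraic closure of $\mathbb F_p$. A \emph{pair} $(X,\Delta)$ is a normal variety with an effective $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier. We follow \cite{Kollar} for singularities of pairs.

\subsection{$F$-splitting numbers}\label{sec:numbers}

Let $(X,\Delta)$ be a pair over $k$, and suppose $r(K_X+\Delta)$ is Cartier with $p\nmid r$. Call $e\ge1$ \emph{admissible} if $r$ divides $p^e-1$. For a local ring $(R,\m)$ of $X$, put
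\[
\sC^\Delta_e=\Hom_R\bigl(F^e_*R(\lceil(p^e-1)\Delta\rceil),R\bigr),\qquad
I_e=\{u\in R\mid \varphi(u)\in\m\text{ for all }\varphi\in\sC_e^\Delta\}.
\]
The pair is \emph{$F$-pure} at $\m$ if $I_e\neq R$ for some $e\geq1$. Its \emph{splitting prime} is then $P=\bigcap_eI_e$, the largest proper ideal preserved by all the $\sC^\Delta_e$ \cite[Proposition 2.12]{BST}. If $\varphi\in\sC^\Delta_e$ and $\varphi(u)=1$, composing $\varphi$ with powers of $\varphi(u\cdot{-})$ shows that $u\notin I_{je}$ for all $j\ge1$. Hence only admissible $e$ are needed in both definitions.

At a closed point, the splitting number $a_e$ equals $\dim_kR/I_e$ \cite[Proposition 3.5]{BST}. In the $F$-pure case, $a_e/p^{e\dim(R/P)}$ tends to the $F$-splitting ratio as $e\to\infty$ through admissible values \cite[Theorem 4.2]{BST}.

\subsection{Reduction modulo $p$}\label{sec:reduction}

Any finite collection of complex algebraic data is defined over a finitely generated subring $A\subseteq\C$, which we take to be smooth over $\mathbb Z$. A \emph{reduction} is the base change along a homomorphism $A\to k$, and is marked by a subscript $k$. A statement holds for a \emph{general} reduction if it holds for all reductions after enlarging $A$. By Chevalley's theorem, this discards only points lying in a proper closed subset of the original $\Spec A$. A set of reductions is \emph{dense} if the kernels of the maps $A\to k$ are dense in $\Spec A$.

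We use generic freeness without comment. For finitely many coherent sheaves on schemes projective over an affine base, it lets us assume that reduction commutes with cohomology and preserves given injections. We may also assume that $p$ exceeds any given bound. \emph{All constants below are chosen in characteristic zero, before the reduction.}

\subsection{The Cartier operator}\label{sec:cartier}

Let $\Car$ denote the Cartier operator on rational forms of top degree on a variety over $k$. It is additive, and $\Car(u^p\eta)=u\Car(\eta)$. In \'etale coordinates $x_1,\dots,x_n$, and for $0\le\beta_i<p$, it fixes $x^\beta\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}$ if $\beta=0$ and kills it otherwise. It kills exact forms, preserves regular forms on smooth varieties, and commutes with residues and with separable extensions of the function field.

Now let $W\to T$ be smooth and projective of relative dimension $m$, where $T=\Spec O$ has \'etale coordinates $t_1,\dots,t_d$. Fibers need not be connected. Assume that relative Hodge cohomology is locally free and that the Hodge spectral sequence degenerates, as holds for a general reduction of a complex family. Put
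\[
H=H^m_{\mathrm{dR}}(W/T)\supseteq G=H^0(W,\Omega^m_{W/T}),
\]
and let $\partial_j=\partial/\partial t_j$ act on $H$ by the Gauss--Manin connection. Wedging with $dt=dt_1\wedge\dots\wedge dt_d$ identifies $G$ with $H^0(W,\Omega_W^{m+d})$.

The module $H$ has an increasing \emph{conjugate filtration} $N_\bullet$, which is horizontal and commutes with base change. The Cartier isomorphism identifies $\gr^N_iH$ with $F_T^*H^{m-i}(W,\Omega^i_{W/T})$, carrying its canonical connection \cite[\S2.3]{Katz}. The same holds in every cohomological degree. When $T$ is a point, these structures are compatible with pullback, cup products, the K\"unneth formula and Poincar\'e duality; see \cite{Katz,Wedhorn}.

Let $\Psi\colon H\to F_T^*G$ be the projection to the top graded piece. If $\Psi(v)=\sum u_j\otimes g_j$ with $u_j\in O$ and $g_j\in G$, define
\begin{equation}\label{eq:defC}
\Car(v)=\sum_j\frac{\Car(u_j\,dt)}{dt}\,g_j\in G .
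\end{equation}
We need three properties of this map.
\begin{itemize}
\item[(C1)] $\Car(u^pv)=u\Car(v)$ and $\Car(\partial_jv)=0$ for $u\in O$ and $v\in H$.
\item[(C2)] Suppose $v$ is represented by a relative \v Cech--de Rham cocycle, with component $\eta\in\Omega^m_{W/T}(U)$ on a member $U$ of the cover. Then $\Car(v)|_U=\Car(\eta\wedge dt)$. In particular, \eqref{eq:defC} extends the usual Cartier operator on $G$.
\item[(C3)] For $g\in G$, we have $\Car^e(Og)\ne0$ if and only if $\Car^e(g|_{W_t})\neq0$ for some closed point $t\in T$.
\end{itemize}
Property (C1) holds because $\Psi$ is $O$-linear and horizontal. For the others, complete $t$ to local \'etale coordinates $(x,t)$ on $W$. The coordinate formula factors $\Car^e$ as the operator in $x$ followed by the operator in $t$. For $e=1$ the first factor defines $\Psi$, which gives (C2). In general the first factor is an $O$-linear map $G\to F_T^{e*}G$ commuting with base change. The second kills no non-zero $O$-submodule of $F_T^{e*}G$. This gives (C3).

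\section{The Cartier operator on a direct image}\label{sec:direct}

Throughout this section, $Z=\Spec B$ is a complex affine variety of dimension $d$, with a Noether normalization $\C[t]=\C[t_1,\dots,t_d]\subseteq B$. We fix a projective surjection $f\colon W\to Z$ from a smooth variety of dimension $n=d+m$, and set
\[
\cF=H^0(W,\Omega^n_W).
\]
This is a finitely generated torsion-free $B$-module. The following result contains the substance of the paper.

\begin{theorem}\label{thm:cartier}
Let $0\ne\omega\in\cF$. There is an $\varepsilon>0$ such that the following holds for a general reduction and every $e\ge1$. If $0\neq\Car^e(B_k\omega)\subseteq B_k\omega$, then
\[
\Car^e(bB_k\omega)=B_k\omega
\]
for every non-zero $b\in k[t]$ of degree at most $\varepsilon p^e$.
\end{theorem}

The proof follows two lemmas and a proposition. Choose $0\ne c\in B$ and put $O=B[1/c]$, in such a way that $T=\Spec O$ is \'etale over $\mathbb A^d$ and $W_T\to T$ is smooth. Blowing up $W$ over $V(c)$ does not change $\cF$, so we may assume that $E=\Div_W(c)_{\mathrm{red}}$ has simple normal crossings. Put $H=H^m_{\mathrm{dR}}(W_T/T)$. As in Section~\ref{sec:cartier}, we regard $\cF\subseteq G\subseteq H$.

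\subsection{Projectors}\label{sec:projectors}

Let $\cD=O\langle\partial_1,\dots,\partial_d\rangle$ be the ring of differential operators on $T$, and let $\cE=\End_{\cD}(H)$. Let $Y$ be a smooth projective compactification, possibly disconnected, of $W_T\times_TW_T$. Restrict a class on $Y$ to the fibers, take its K\"unneth component in $H\otimes H$, and apply Poincar\'e duality. This defines a map
\[
\rho\colon H^{2m}_{\mathrm{dR}}(Y)\to\cE .
\]

We use the following results of Deligne \cite[4.1.1, 4.1.2 and 4.2.6]{HodgeII}. The monodromy of $H$ is semisimple. Every monodromy-invariant endomorphism is in the image of $\rho$. The algebra $\cE$ has a Hodge structure of weight zero, compatible with its action on every fiber, and $\rho$ is a morphism of Hodge structures of type $(-m,-m)$.

In particular, $H$ is a semisimple $\cD$-module and $\cE\cong\prod_jM_{n_j}(\C)$. Put $s=\sum n_j$. The Hodge grading of $\cE$ is the grading by eigenvalues of a derivation, which is inner and semisimple. Its degree zero part therefore contains a full algebra of diagonal matrices. So there are orthogonal primitive idempotents
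\[
\pi_1,\dots,\pi_s\in\cE,\qquad \pi_1+\dots+\pi_s=1,
\]
all of type $(0,0)$. They preserve the Hodge filtration of $H$, and hence preserve $G$.

We spread out all these data. Thus $\cE_k=\prod_jM_{n_j}(k)$ acts on $H_k$, and $\rho_k$ takes values in $\cE_k$. Note that $\cE_k$ denotes the reduction of $\cE$; the connection $H_k$ has many more horizontal endomorphisms.

\begin{lemma}\label{lem:projectors}
For a general reduction, there are primitive idempotents $\tilde\pi_1,\dots,\tilde\pi_s\in\cE_k$ such that
\[
\pi_i\circ\Car=\Car\circ\tilde\pi_i\quad\text{on }H_k .
\]
Moreover, $\tilde\pi_i$ and $\pi_i$ have the same rank on $H_k$.
\end{lemma}

\begin{proof}
Put $a=\sum_i i\pi_i$. Since $a$ has type $(0,0)$, we can write $a=\rho(\zeta)$ with $\zeta$ in the $m$-th step of the Hodge filtration. Let $\bar\zeta\in H^m(Y,\Omega_Y^m)$ be its graded class.

For a general reduction the Hodge spectral sequence of $Y_k$ degenerates. By counting dimensions, so does the conjugate one. Hence there is a class $\tilde\zeta\in N_mH^{2m}_{\mathrm{dR}}(Y_k)$ whose graded class corresponds to the Frobenius twist of $\bar\zeta$. Put $\tilde a=\rho_k(\tilde\zeta)\in\cE_k$.

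Let $t\in T_k$ be a closed point, and let $H_t$ be the fiber of $H_k$. The middle K\"unneth component of $\tilde\zeta|_{W_t\times W_t}$ lies in $\sum_iN_iH_t\otimes N_{m-i}H_t$. The spaces $N_iH_t$ and $N_jH_t$ pair to zero when $i+j<m$. It follows that $\tilde a$ preserves $N_\bullet H_t$. The Cartier isomorphism respects pullback, products and duality. So the endomorphism that $\tilde a$ induces on $\gr^NH_t$ is the Frobenius twist of the one that $a$ induces on the Hodge graded pieces of $H_t$.

This has two consequences. First, the top graded piece gives $\Psi\circ\tilde a=F_T^*(a|_G)\circ\Psi$ on every closed fiber, and hence on $H_k$. By \eqref{eq:defC},
\begin{equation}\label{eq:intertwine}
\Car\circ\tilde a=a\circ\Car .
\end{equation}
Second, the eigenvalues of $\tilde a$ on $H_t$ are $i^p=i$ for $1\le i\le s$, and $i$ has multiplicity $\operatorname{rank}\pi_i>0$. These eigenvalues are distinct when $p>s$. As $\sum n_j=s$, an element of $\prod_jM_{n_j}(k)$ with $s$ distinct eigenvalues is diagonalizable, and its spectral idempotents are primitive.

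Let $g_i\in\mathbb F_p[z]$ satisfy $g_i(j)=\delta_{ij}$ for $1\le j\le s$, and put $\tilde\pi_i=g_i(\tilde a)$. We have $\pi_i=g_i(a)$, and $\Car$ is $\mathbb F_p$-linear. The lemma now follows from \eqref{eq:intertwine}.
\end{proof}

\subsection{Surjectivity}

The Cartier operator need not map $\cF_k$ onto itself. The next lemma shows that it reaches all of $\cF_k$ from $H_k$, even if we only use classes divisible by a high power of $c$.

\begin{lemma}\label{lem:surjective}
There are a finite-dimensional $\C$-subspace $V_0\subseteq H$ and a number $0<\delta<1$ such that, for a general reduction,
\[
\cF_k\subseteq\Car\bigl(c^{\lfloor\delta p\rfloor}B_kV_{0,k}\bigr).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a finite model for de Rham cohomology.}
Choose members $D_0,\dots,D_l$ of an $f$-very ample linear system with empty intersection. Put $U_i=W\setminus D_i$ and $D_I=\sum_{i\in I}D_i$. Fix $h$ so large that the sheaves $\Omega_W^i(\log E)((h+i)D_I)$, for $I\neq\emptyset$, have no higher cohomology. Let $K^\bullet$ be the total complex of
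\[
K^{i,j}=\bigoplus_{|I|=j+1}H^0\bigl(W,\Omega_W^i(\log E)((h+i)D_I)\bigr).
\]
It is a subcomplex of the \v Cech complex of $\Omega^\bullet_W(\log E)$ for the affine cover $\{U_i\}$. Its terms are finitely generated over $B$. By cohomology and base change, they become projective over $O$ after inverting $c$.

For fixed $i$, the complex $K^{i,\bullet}$ is obtained from an acyclic Koszul resolution of $\Omega^i_W(\log E)$, so it computes the cohomology of that sheaf. This remains true for a general reduction. Multiplying by $c^\nu$, we see that $c^\nu K_k^\bullet$ computes the hypercohomology of the complex $c^\nu\Omega^\bullet_{W_k}(\log E_k)$, for every $\nu\ge0$.

For a cochain $\xi$, write $\xi|_{U_0}$ for its component of \v Cech degree zero on $U_0$. Let $\xi_1,\dots,\xi_g$ generate $K^n$ over $B$.

\smallskip
\emph{Step 2: projection to $H$.}
We claim that there are finitely many classes $v_{i\beta}\in H$ with the following property. For a general reduction and every cocycle $\xi=\sum u_i\xi_i$ with $u_i\in B_k$,
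\begin{equation}\label{eq:project}
\Car(\xi|_{U_0})=\Car\Bigl(\sum_{i,\beta}\partial^\beta(u_i)\,v_{i\beta}\Bigr).
\end{equation}

We first work over $\C$. Let $\check K^\bullet$ be the full \v Cech--de Rham complex of $W_T$. Form the complex of right $\cD$-modules $M=\check K\otimes_O\cD$, with differential
\[
\xi\otimes P\longmapsto d\xi\otimes P+\sum_j(dt_j\cup\xi)\otimes\partial_jP .
\]
This is the usual complex for the $\cD$-module direct image, and $M\otimes_{\cD}O=\check K$. The elements $(\eta\wedge dt)\otimes1$ form a copy of the relative \v Cech--de Rham complex, shifted by $d$. Its inclusion in $M$ is a quasi-isomorphism, by exactness of the Koszul complex on the symbols of the $\partial_j$. Thus $H^{d+j}(M)=H^j_{\mathrm{dR}}(W_T/T)$. Since $H$ is projective, we can choose an $O$-linear map $\sigma\colon H\to\check K^n$ of the form $\sigma(v)=\eta_v\wedge dt$, where $\eta_v$ is a relative cocycle representing $v$.

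Let $\ell\in\check K^2$ be the $d\log$ cocycle of our very ample line bundle. It has \v Cech degree one. Cup product with $\ell$ on the right gives a map of complexes $M\to M[2]$. By hard Lefschetz, $\ell^j\colon H^{n-j}(M)\to H^{n+j}(M)$ is an isomorphism for all $j\geq0$. By \cite[Th\'eor\`eme 1.5]{Del68}, a bounded complex with this property is the direct sum of its shifted cohomology modules in the derived category.

We therefore have a quasi-isomorphism $\iota=\sum\iota_j\colon\bigoplus Q_j\to M$, where $Q_j$ is a projective resolution of $H^j(M)$ placed in degrees at most $j$. We adjust it in two ways. For $j>n$, replace $Q_j$ by a shift of $Q_{2n-j}$, and replace $\iota_j$ by $\iota_{2n-j}\cup\ell^{j-n}$. For $j=n$, take the last term of $Q_n$ to be $H\otimes_O\cD$, and change $\iota_n$ by a homotopy so that it equals $\sigma\otimes1$ on that term.

The complex $K[1/c]\otimes_O\cD$ is bounded with projective terms. Its inclusion in $M$ therefore factors through $\iota$ up to homotopy. Consider this statement in degree $n$, and take components on $U_0$. The $Q_j$ with $j<n$ vanish in degree $n$. Those with $j>n$ contribute nothing, since a multiple of $\ell$ has no component of \v Cech degree zero. We obtain an identity
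\begin{equation}\label{eq:homotopy}
z|_{U_0}=(\sigma\otimes1)(\Pi z)|_{U_0}+d(\Theta z)+\Theta(dz)
\qquad\text{for }z\in K^n[1/c]\otimes_O\cD .
\end{equation}
Here $\Pi$ is a $\cD$-linear map to $H\otimes_O\cD$, and $\Theta$ is a $\cD$-linear map of degree $-1$ to $\Omega^\bullet(U_0\cap W_T)\otimes_O\cD$. Define the $v_{i\beta}$ by $\Pi(\xi_i\otimes1)=\sum_\beta v_{i\beta}\otimes\partial^\beta$.

The maps in \eqref{eq:homotopy} have finitely presented sources. After enlarging $A$, they and the identity are therefore defined over $\cD_A=\bigoplus_\beta O_A\partial^\beta$. Now tensor over $\cD_A$ with $O_k$. For a cocycle $\xi=\sum u_i\xi_i$, we find that
\[
\xi|_{U_0}-\sigma\Bigl(\sum_{i,\beta}\partial^\beta(u_i)v_{i\beta}\Bigr)\Big|_{U_0}
\]
is an exact form. Together with (C2), this proves \eqref{eq:project}. Let $V_0$ be the span of the $v_{i\beta}$.

\smallskip
\emph{Step 3: conclusion.}
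Choose an integer $\mu\ge1$ with $\Div_W(c)\le\mu E$, and put $\nu=\lfloor p/\mu\rfloor$. The pair $(W_k,E_k)$ lifts to the Witt vectors of length two, and $p>n$. By \cite[\S4.2]{DI}, the complex $F_*\Omega^\bullet_{W_k}(\log E_k)$ is then the direct sum of its shifted cohomology sheaves. Twisting by $\cO(-E_k)$ shows that the map
\[
\mathbb H^n\bigl(W_k,\Omega^\bullet_{W_k}(\log E_k)(-pE_k)\bigr)\longrightarrow H^0\bigl(W_k,\Omega^n_{W_k}(\log E_k)(-E_k)\bigr)=\cF_k
\]
is surjective. This map sends the class of a cocycle $\xi$ to $\Car(\xi|_{U_0})$.

The complex on the left is contained in $c^\nu\Omega^\bullet_{W_k}(\log E_k)$, and $\Car$ kills exact forms. By Step 1, every element of $\cF_k$ thus equals $\Car(\xi|_{U_0})$ for a cocycle $\xi=\sum u_i\xi_i$ with $u_i\in c^\nu B_k$. Only finitely many $\beta$ occur in \eqref{eq:project}. So there is a constant $\kappa_0$ with $\partial^\beta(c^\nu B_k)\subseteq c^{\nu-\kappa_0}B_k$ for all of them. The lemma follows with $\delta=1/(2\mu)$.
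\end{proof}

\subsection{Positivity}

We now replace the space $V_0$ by a single class.

\begin{proposition}\label{prop:single}
Let $V\subseteq H$ be a finite-dimensional $\C$-subspace. There is an $\varepsilon_1>0$ such that the following holds for a general reduction. If $v\in V_k$ satisfies $\tilde\pi_iv\ne0$, and $b\in k[t]$ is non-zero of degree at most $\varepsilon_1p$, then
\[
\pi_i\cF_k\subseteq\pi_i\Car(bB_kv).
\]
\end{proposition}

\begin{proof}
Enlarge $V$ so that it contains $V_0$, generates $H$ over $O$, and is stable under $\cE$. Write $V=\bigoplus_j\C^{n_j}\otimes V_j$, so that $\End_{\cE}(V)=\prod_j\End(V_j)$. Since $\cE$ is semisimple, every $\cE$-linear endomorphism of $V$ extends to $H$. Since $H$ is a semisimple $\cD$-module, the Jacobson density theorem shows that such an endomorphism agrees on $V$ with an element of $\cD$. Choose finitely many $P_l\in\cD$ which induce the matrix units of $\prod_j\End(V_j)$, and spread them out.

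The idempotent $\tilde\pi_i$ is primitive, so $\tilde\pi_iV_k=L\otimes V_{j,k}$ for one index $j$ and one line $L\subseteq k^{n_j}$. This is a simple module over $\End(V_{j,k})$. It is therefore generated by $\tilde\pi_iv$:
\begin{equation}\label{eq:simple}
\tilde\pi_iV_k=\sum_lk\cdot\tilde\pi_iP_lv .
\end{equation}
Let $P_l^*$ be the formal adjoint of $P_l$ with respect to $dt$. By (C1),
\begin{equation}\label{eq:parts}
\Car(u\,P_lv)=\Car\bigl(P_l^*(u)\,v\bigr)\qquad\text{for }u\in O_k .
\end{equation}

Put $\Lambda=B_kV_k$. A fixed power of $c$ clears the denominators in $\partial_jB$, in $\partial_jV$, and in the coefficients of the $P_l^*$. By the Leibniz rule there is thus a constant integer $\kappa\ge1$ such that
\[
P_l^*(c^\kappa b^\kappa B_k)\subseteq bB_k\qquad\text{and}\qquad\partial_j(c^{\nu+\kappa}\Lambda)\subseteq c^\nu\Lambda
\]
for all $b\in B_k$, all $\nu\ge0$, and all $j$ and $l$.

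For $g\in k[t]$ and $\nu\geq0$, say that $(g,\nu)$ is \emph{good} if
\[
\pi_i\Car(c^\nu g\Lambda)\subseteq\pi_i\Car(bB_kv).
\]
We first check that $(b^\kappa,\kappa)$ is good. Take $w\in V_k$ and $u\in c^\kappa b^\kappa B_k$. By \eqref{eq:simple} there are $\lambda_l\in k$ with $\tilde\pi_iw=\tilde\pi_i\sum\lambda_lP_lv$. Lemma~\ref{lem:projectors} and \eqref{eq:parts} give
\[
\pi_i\Car(uw)=\Car(u\tilde\pi_iw)=\pi_i\Car\Bigl(u\sum_l\lambda_lP_lv\Bigr)=\pi_i\Car\Bigl(\sum_l\lambda_lP_l^*(u)v\Bigr)\in\pi_i\Car(bB_kv).
\]
Next, if $(g,\nu)$ is good, then so is $(\partial_jg,\nu+\kappa)$. Indeed, for $w\in c^{\nu+\kappa}\Lambda$, property (C1) gives $\Car((\partial_jg)w)=-\Car(g\,\partial_jw)$, and $\partial_jw\in c^\nu\Lambda$.

Take $\varepsilon_1=\delta/(2\kappa^2)$. The polynomial $b^\kappa$ then has degree less than $p$, so some sequence of $\kappa\deg b$ partial derivatives takes it to a non-zero constant. Hence $(1,\kappa+\kappa^2\deg b)$ is good. For large $p$ we have $\kappa+\kappa^2\deg b\le\lfloor\delta p\rfloor$, and Lemma~\ref{lem:surjective} finishes the proof.
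\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cartier}]
The case $d=0$ is trivial, so assume $d\ge1$. Extend $W\to\mathbb A^d$ to a morphism $\bar f\colon\overline W\to\mathbb P^d$ from a smooth projective variety. Filter $\cF$ by the order of pole at infinity:
\[
\cF^{\le j}=H^0\bigl(\overline W,\Omega^n_{\overline W}\otimes\bar f^*\cO(j)\bigr).
\]
Define $\cF_k^{\le j}$ in the same way on $\overline W_k$. Since $\Car$ preserves regular forms,
\begin{equation}\label{eq:degree}
\Car^{e-1}\bigl(\cF_k^{\le jp^{e-1}}\bigr)\subseteq\cF_k^{\le j}.
\end{equation}
Choose $j_0,h\geq1$ such that $\omega\in\cF^{\le j_0}$ and the torsion-free sheaf $\bar f_*\Omega^n_{\overline W}$ embeds in $\cO(j_0)^{\oplus h}$. For a general reduction we obtain an embedding $\cF_k\subseteq k[t]^{\oplus h}$, in which the elements of $\cF_k^{\le j}$ have degree at most $j+j_0$. Apply Proposition~\ref{prop:single} to $V=\cF^{\le d+j_0}$, and put $\varepsilon=\varepsilon_1/(2h)$.

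For $0\ne b\in k[t]$, consider the $k[t]$-module $M_b=\Car^{e-1}(b\,k[t]\,\omega)$. It is generated by the forms $\Car^{e-1}(bt^\beta\omega)$ with $0\le\beta_i<p^{e-1}$. By \eqref{eq:degree}, these lie in $\cF_k^{\le j(b)}$, where
\[
j(b)=\lceil\deg(b)/p^{e-1}\rceil+d+j_0 .
\]
In particular, the generators of $M_1$ lie in $V_k$.

The fraction field of $B_k$ is separable over $k(t)$, so it is spanned by $k[t]$ over its subfield of $p^e$-th powers. The hypothesis therefore implies $\Car(M_1)\ne0$. Choose a generator $v\in V_k$ of $M_1$ with $\Car(B_kv)\ne0$. Then
\[
0\ne\Car(B_kv)\subseteq\Car^e(B_k\omega)\subseteq B_k\omega .
\]
Choose $i$ with $\pi_i\omega\ne0$ in $H_k$. As $H_k$ is torsion-free, $\pi_i$ is injective on $B_k\omega$. Thus $\Car(B_k\tilde\pi_iv)=\pi_i\Car(B_kv)\neq0$, and so $\tilde\pi_iv\ne0$.

Now suppose $\deg b\le\varepsilon p^e$. Since $bM_1\subseteq M_b$, we have $v\in M_b\otimes k(t)$. Select a basis of this vector space among the generators of $M_b$, and let $b'$ be a non-zero maximal minor of its matrix of coordinates in $k[t]^{\oplus h}$. Cramer's rule gives $b'v\in M_b$. Moreover, for large $p$,
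\[
\deg b'\le h\bigl(j(b)+j_0\bigr)\le h(\varepsilon p+1+d+2j_0)\le\varepsilon_1p .
\]
By Proposition~\ref{prop:single},
\[
\pi_i\omega\in\pi_i\Car(b'B_kv)\subseteq\pi_i\Car^e(bB_k\omega).
\]
Since $\pi_i$ is injective on $B_k\omega$, we conclude that $\omega\in\Car^e(bB_k\omega)$.
\end{proof}

\section{Applications}

\subsection{The splitting prime and the $F$-splitting ratio}

We begin by putting adjunction in the form required by Theorem~\ref{thm:cartier}. The computation is of the kind used in \cite{SchAdj,DS}.

\begin{lemma}\label{lem:adjunction}
Let $(X,\Delta)$ be an affine complex log canonical pair with $r(K_X+\Delta)\sim0$. Let $Z=\Spec B$ be an lc center contained in every other one. Then there are a smooth variety $W$, a projective surjection $W\to Z$, and a non-zero regular form $\omega$ of top degree on $W$, with the following property.

For a general reduction and every admissible $e$, the $F^e_*\cO_{X_k}$-module $\sC_e^{\Delta_k}$ has a generator $\varphi_e$ which preserves the ideal of $Z_k$. The induced map $\bar\varphi_e$ on $B_k$ satisfies
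\begin{equation}\label{eq:adjunction}
\bar\varphi_e(b)\,\omega=\Car^e(b\omega).
\end{equation}

We have $\dim W<\dim X$ unless $Z=X$, in which case $\dim W=\dim X$. If $r=1$, then $W$ resolves a variety which is projective over $Z$, has canonical singularities, and has its canonical sheaf generated by $\omega$.
\end{lemma}

\begin{proof}
Let $\theta$ be a rational $r$-canonical form on $X$ with divisor $-r\Delta$. Take a projective crepant dlt modification $(X',\Delta')\to(X,\Delta)$ \cite[\S1.4]{Kollar}. Let $S$ be minimal among the lc centers of $(X',\Delta')$ that map onto $Z$. Any lc center inside $S$ maps onto an lc center inside $Z$, and hence onto $Z$. So $S$ contains no smaller lc center. By dlt adjunction \cite[4.16--4.19]{Kollar}, $S$ is normal, and the residue $\theta_S$ of $\theta$ has divisor $-r\Delta_S$ for a klt pair $(S,\Delta_S)$.

At the generic point of $S$, choose \'etale coordinates $(y,z)$ on $X'$ such that $S=V(y_1,\dots,y_l)$ and $\Delta'=\Div(y_1\cdots y_l)$. Put
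\[
\eta=\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_l}{y_l}\wedge dz ,
\]
where $dz$ is the wedge product of the $dz_j$. Then $\theta=g\eta^{\otimes r}$ for a unit $g\in\cO_{X',S}$, and $\theta_S=\bar g(dz)^{\otimes r}$.

Choose $w$ with $w^r=\bar g$. Let $W$ be a projective resolution of the normalization of $S$ in $\C(S)(w)$, and put $\omega=w\,dz$. For a prime divisor $D$ on $W$, the integer $1+\operatorname{ord}_D\omega$ is a ramification index times a log discrepancy of $(S,\Delta_S)$. It is therefore positive, so $\omega$ is regular. If $r=1$, then $\Delta_S$ is integral and hence zero. In that case $S$ is klt with $K_S\sim0$, so it is canonical.

Pass to a general reduction, put $q=p^e$, and define
\[
\varphi_e(u)=\Car^e\bigl(u\,g^{(1-q)/r}\eta\bigr)/\eta .
\]
Under duality for Frobenius, this map corresponds to the section $\theta^{(1-q)/r}$ of $\cO((1-q)K_{X_k})$. That section has divisor $(q-1)\Delta_k$, so $\varphi_e$ generates $\sC_e^{\Delta_k}$; see \cite[\S3]{SchAdj}.

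Since $\Car$ commutes with residues, $\varphi_e$ preserves $\cO_{X'_k,S_k}$ and its maximal ideal. On the residue field it induces $u\mapsto\Car^e(u\bar g^{(1-q)/r}dz)/dz$. The maximal ideal contracts to the ideal of $Z_k$, which is therefore preserved. Finally, \eqref{eq:adjunction} follows from $w=w^q\bar g^{(1-q)/r}$.
\end{proof}

An intersection of lc centers is a union of lc centers, and every point lies on a unique minimal one \cite[Chapter 4]{Kollar}. For an lc center $Z$, let $Z^\circ$ be the complement in $Z$ of the centers that do not contain $Z$. The sets $Z^\circ$ form a finite partition of $X$, and this remains true after a general reduction.

\begin{theorem}\label{thm:main}
Let $(X,\Delta)$ be a complex log canonical pair with $r(K_X+\Delta)$ Cartier. There is a $\gamma>0$ such that the following holds for a general reduction, every lc center $Z$, and every closed point $x\in Z_k^\circ$.
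\begin{enumerate}
\item The pair $(X_k,\Delta_k)$ is $F$-pure at $x$ if and only if it is $F$-pure at the generic point of $Z_k$.
\item In that case, the splitting prime at $x$ is the ideal of $Z_k$, and
\[
\gamma\,p^{e\dim Z}\le a_e\le p^{e\dim Z}
\]
for every admissible $e$. In particular, the $F$-splitting ratio at $x$ is at least $\gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Cover each $Z^\circ$ by finitely many affine open subsets of $X$ that satisfy the hypotheses of Lemma~\ref{lem:adjunction}. It is enough to treat one of them. Put $d=\dim Z$, and take $\varepsilon$ from Theorem~\ref{thm:cartier}.

The $F$-pure locus is open, which gives one direction of (a). Suppose conversely that the pair is $F$-pure at the generic point of $Z_k$. This means that $\bar\varphi_e\ne0$ for some admissible $e$. By \eqref{eq:adjunction}, all the $\bar\varphi_e$ are powers of the first one. A non-zero such map is surjective on the fraction field of $B_k$, so all of them are non-zero. Theorem~\ref{thm:cartier} now gives, for every admissible $e$,
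\begin{equation}\label{eq:onto}
\bar\varphi_e(bB_k)=B_k\qquad\text{whenever }0\ne b\in k[t]\text{ and }\deg b\le\varepsilon p^e .
\end{equation}
Taking $b=1$ proves (a).

Let $(\bar R,\bar\m)$ be the local ring of $Z_k$ at $x$. The ideal $I_e$ contains the ideal of $Z_k$, and its image in $\bar R$ is
\[
\bar I_e=\{u\in\bar R\mid\bar\varphi_e(u\bar R)\subseteq\bar\m\}.
\]
Every non-zero ideal of $\bar R$ contains a non-zero element of $k[t]$. So \eqref{eq:onto} gives $\bigcap_e\bar I_e=0$, which identifies the splitting prime.

By \eqref{eq:onto} again, the polynomials of degree at most $\varepsilon p^e$ inject into $\bar R/\bar I_e$. Hence
\[
a_e=\dim_k\bar R/\bar I_e\ge\binom{\lfloor\varepsilon p^e\rfloor+d}{d}\ge\frac{\varepsilon^d}{d!}\,p^{ed}.
\]
Finally, $\dim_k\bar R/\bar I_e$ is the rank of a free summand of $F^e_*\bar R$, by \cite[Proposition 3.5]{BST} applied to the Cartier subalgebra generated by $\bar\varphi_e$. It is therefore at most $p^{ed}$.
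\end{proof}

An \emph{$F$-pure center} is a subvariety at whose generic point the pair is $F$-pure, with splitting prime equal to the maximal ideal.

\begin{corollary}
For a general reduction of a complex log canonical pair, the non-$F$-pure locus is a union of reductions of lc centers. The $F$-pure centers are exactly the reductions of the remaining lc centers.
\end{corollary}

\begin{proof}
The non-$F$-pure locus is closed, and by Theorem~\ref{thm:main}(a) it is a union of sets $Z_k^\circ$. Any $Z_k$ not contained in it is an $F$-pure center by Lemma~\ref{lem:adjunction}.

Conversely, let $Z'$ be an $F$-pure center with generic point in $Z_k^\circ$. Choose a closed point $x\in Z'\cap Z_k^\circ$ at which the pair is $F$-pure. The ideal of $Z'$ is preserved by every $\sC_e^{\Delta_k}$, so it is contained in the splitting prime at $x$. By Theorem~\ref{thm:main}(b), $Z_k\subseteq Z'$. Hence $Z'=Z_k$.
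\end{proof}

\subsection{$F$-pure type}

By a \emph{Calabi--Yau variety} we mean a projective variety with canonical singularities and trivial canonical sheaf. Call a reduction \emph{weakly ordinary} if $\Car$ does not kill its volume form. The ordinarity conjecture for these varieties is the following assertion.
\begin{itemize}
\item[$(\mathrm O_m)$] Every complex Calabi--Yau variety of dimension at most $m$ has a dense set of weakly ordinary reductions.
\end{itemize}
It is known for $m\le2$. The case of elliptic curves is classical, abelian surfaces are treated in \cite{OgusHodge}, and K3 surfaces in \cite{JR,BZ}; see \cite[\S3]{FT}.

\begin{corollary}\label{cor:dense}
Let $X$ be a complex $\Q$-Gorenstein log canonical variety, and let $x$ be a closed point whose minimal lc center has codimension at most $m+1$. If $(\mathrm O_m)$ holds, then $X$ has dense $F$-pure type at $x$. In particular, this is true unconditionally when the codimension is at most three.

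Conversely, $(\mathrm O_m)$ holds if every $\Q$-Gorenstein log canonical singularity of dimension at most $m+1$ has dense $F$-pure type.
\end{corollary}

\begin{proof}
The local ring at $x$ is a direct summand of its index one cover. The cover is log canonical, and its lc centers map onto lc centers of $X$. As $F$-purity passes to direct summands, we may assume that $K_X$ is Cartier.

Shrink $X$ and apply Lemma~\ref{lem:adjunction} with $r=1$. Choose a general complex point $t\in Z$. A component of $W_t$ resolves a Calabi--Yau variety of dimension at most $m$, whose volume form is induced by $\omega$. Consider a general reduction at which this variety is weakly ordinary. By (C3) and \eqref{eq:adjunction} we have $\bar\varphi_1\ne0$. So $X_k$ is $F$-pure at the generic point of $Z_k$, and hence at $x_k$ by Theorem~\ref{thm:main}.

For the converse, argue as in \cite{FT}. The cone over a polarized Calabi--Yau variety is log canonical with trivial canonical class, and a general reduction of it is $F$-pure exactly when the base is weakly ordinary.
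\end{proof}

Large monodromy can take the place of the ordinarity conjecture.

\begin{corollary}\label{cor:monodromy}
In the situation of Lemma~\ref{lem:adjunction}, suppose $r=1$, and let $H$ be the connection attached to $W\to Z$ in Section~\ref{sec:direct}. Assume that $H=H'\oplus H''$, where $H'$ is irreducible and contains $\omega$, and no irreducible summand of $H''$ has the same rank as $H'$. Then every general reduction of $(X,\Delta)$ is $F$-pure along $Z_k$.
\end{corollary}

\begin{proof}
The projection onto $H'$ is central and primitive in $\cE$, so it is one of the $\pi_i$. It is the only primitive idempotent of $\cE_k$ with its rank on $H_k$. Lemma~\ref{lem:projectors} therefore gives $\tilde\pi_i=\pi_i$, and $\tilde\pi_i\omega=\omega\ne0$. Proposition~\ref{prop:single}, with $v=\omega$ and $b=1$, shows that $\Car(B_k\omega)\ne0$. Now apply \eqref{eq:adjunction} and Theorem~\ref{thm:main}.
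\end{proof}

Theorem~\ref{thm:cartier} also applies to projective varieties. For surfaces, compare \cite{GT}.

\begin{corollary}\label{cor:global}
Let $X$ be a smooth complex projective variety with $-K_X$ semiample of Iitaka dimension $\kappa$. Let $W$ be the total space of its canonical bundle, and put $Z=\Spec\bigoplus_{j\ge0}H^0(X,-jK_X)$. A general reduction $X_k$ is globally $F$-split if and only if a general closed fiber of $W_k\to Z_k$ is weakly ordinary. If $\kappa\ge\dim X-2$, this happens for a dense set of reductions.
\end{corollary}

\begin{proof}
Write $Z=\Spec B$, so that $B=H^0(W,\cO_W)$. By semiampleness, $W\to Z$ is projective and surjective. The differential $\omega$ of the tautological form on $W$ vanishes nowhere. Thus $\cF=B\omega$, and the general fiber is a smooth Calabi--Yau variety of dimension $\dim X-\kappa$.

Define $\varphi\colon B_k\to B_k$ by $\varphi(b)\omega=\Car(b\omega)$. Locally $\omega=dy\wedge dx$, where $y$ is the fiber coordinate. Hence $\varphi$ sends degree $jp-1$ to degree $j-1$ and kills all other degrees. Its component $H^0(X_k,(1-p)K_{X_k})\to k$ is the evaluation map $\Hom(F_*\cO_{X_k},\cO_{X_k})\to k$.

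So $X_k$ is globally $F$-split if and only if $1\in\varphi(B_k)$. By Theorem~\ref{thm:cartier}, this is equivalent to $\varphi\ne0$. Property (C3) gives the first assertion, and $(\mathrm O_2)$ gives the second.
\end{proof}

\subsection{An example}

We close by showing that Theorem~\ref{thm:main} needs the characteristic to be large relative to the singularity.

\begin{example}\label{ex:legendre}
Let $p\ge5$ and $\lambda\in k[t]$. Over the open subset of the $t$-line where $\lambda\ne0,1$, consider the hypersurface $X=V(g)$ with
\[
g=y^2z-x(x-z)(x-\lambda z).
\]
Blowing up the curve $Z=V(x,y,z)$ shows that $X$ is log canonical, with $Z$ as its only proper lc center. Modulo $(x^p,y^p,z^p)$ we have $g^{p-1}=h(\lambda)(xyz)^{p-1}$, where $h$ is the Hasse polynomial of the Legendre family. Its roots are simple \cite{Igusa}.

By Fedder's description of the splittings of a hypersurface (see \cite[\S4.2]{BST}), the induced pair on $Z$ has boundary $\frac1{p-1}\Div h(\lambda)$. Let $\nu$ be the order of vanishing of $h(\lambda)$ at a point of $Z$. There are three cases.
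\begin{itemize}
\item If $\nu<p-1$, the splitting prime is the ideal of $Z$, and the $F$-splitting ratio is $1-\nu/(p-1)$.
\item If $\nu=p-1$, then $X$ is $F$-pure at the point, and the splitting prime is the maximal ideal.
\item If $\nu\ge p$, then $X$ is not $F$-pure at the point.
\end{itemize}
All three occur with $X$ being $F$-pure at the generic point of $Z$: take $\lambda=\lambda_0+t^\nu$ with $\lambda_0$ supersingular. On the other hand, if $\lambda$ is the reduction of a fixed non-constant complex polynomial, then $\nu\le\deg\lambda$. Only the first case then occurs for large $p$, as Theorem~\ref{thm:main} predicts.
\end{example}

\begin{thebibliography}{CRST18}

\bibitem[AE05]{AE} I.~M. Aberbach and F.~Enescu, \emph{The structure of $F$-pure rings}, Math. Z. \textbf{250} (2005).

\bibitem[AA26]{AA} R.~Ajit and D.~Apsley, \emph{Uniform positivity of the $F$-signature and pure descent of klt singularities}, arXiv:2611.26163.

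\bibitem[BST12]{BST} M.~Blickle, K.~Schwede and K.~Tucker, \emph{$F$-signature of pairs and the asymptotic behavior of Frobenius splittings}, Adv. Math. \textbf{231} (2012).

\bibitem[BZ09]{BZ} F.~Bogomolov and Yu.~Zarhin, \emph{Ordinary reduction of K3 surfaces}, Cent. Eur. J. Math. \textbf{7} (2009).

\bibitem[CRST18]{CRST} J.~Carvajal-Rojas, K.~Schwede and K.~Tucker, \emph{Fundamental groups of $F$-regular singularities via $F$-signature}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem[DS17]{DS} O.~Das and K.~Schwede, \emph{The $F$-different and a canonical bundle formula}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{17} (2017).

\bibitem[Del68]{Del68} P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES \textbf{35} (1968).

\bibitem[Del71]{HodgeII} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

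\bibitem[DI87]{DI} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987).

\bibitem[FT13]{FT} O.~Fujino and S.~Takagi, \emph{On the $F$-purity of isolated log canonical singularities}, Compos. Math. \textbf{149} (2013).

\bibitem[GT16]{GT} Y.~Gongyo and S.~Takagi, \emph{Surfaces of globally $F$-regular and $F$-split type}, Math. Ann. \textbf{364} (2016).

\bibitem[Har98]{Hara} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998).

\bibitem[HW02]{HW} N.~Hara and K.-i. Watanabe, \emph{F-regular and F-pure rings vs. log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002).

\bibitem[Igu58]{Igusa} J.~Igusa, \emph{Class number of a definite quaternion with prime discriminant}, Proc. Nat. Acad. Sci. U.S.A. \textbf{44} (1958).

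\bibitem[JR01]{JR} K.~Joshi and C.~S. Rajan, \emph{Frobenius splitting and ordinarity}, arXiv:math/0110070.

\bibitem[Kat72]{Katz} N.~M. Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. \textbf{18} (1972).

\bibitem[Kol13]{Kollar} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. 200, Cambridge Univ. Press, 2013.

\bibitem[LP26]{LP} H.~Luo and T.~Polstra, \emph{Uniform bounds of $F$-signature and effective ideal containments}, arXiv:2611.25974.

\bibitem[MeS97]{MS} V.~B. Mehta and V.~Srinivas, \emph{A characterization of rational singularities}, Asian J. Math. \textbf{1} (1997).

\bibitem[MuS11]{MuS} M.~Musta\c t\u a and V.~Srinivas, \emph{Ordinary varieties and the comparison between multiplier ideals and test ideals}, Nagoya Math. J. \textbf{204} (2011).

\bibitem[Ogu82]{OgusHodge} A.~Ogus, \emph{Hodge cycles and crystalline cohomology}, in: Hodge cycles, motives, and Shimura varieties, Lecture Notes in Math. 900, Springer, 1982.

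\bibitem[Ogu01]{OgusHasse} A.~Ogus, \emph{On the Hasse locus of a Calabi--Yau family}, Math. Res. Lett. \textbf{8} (2001).

\bibitem[Sch09]{SchAdj} K.~Schwede, \emph{$F$-adjunction}, Algebra Number Theory \textbf{3} (2009).

\bibitem[Sch10]{SchCenters} K.~Schwede, \emph{Centers of $F$-purity}, Math. Z. \textbf{265} (2010).

\bibitem[Tak13]{Tak} S.~Takagi, \emph{Adjoint ideals and a correspondence between log canonicity and $F$-purity}, Algebra Number Theory \textbf{7} (2013).

\bibitem[Tsu23]{Tsuzuki} N.~Tsuzuki, \emph{Minimal slope conjecture of $F$-isocrystals}, Invent. Math. \textbf{231} (2023).

\bibitem[Wed08]{Wedhorn} T.~Wedhorn, \emph{De Rham cohomology of varieties over fields of positive characteristic}, in: Higher-dimensional geometry over finite fields, IOS Press, 2008.

\end{thebibliography}

\end{document}
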